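\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bL}{\bar L}
\newcommand{\tmu}{\tilde\mu}

\title[Coalescence and synchronization rates]{Coalescence and synchronization rates for the\\ stochastic Burgers equation with smooth forcing}
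\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exponents of hyperbolicity for the viscous Burgers equation on the line, driven by Gaussian noise that is white in time and smooth in space. This model has no known exact solution and no explicit invariant measure. The noise strength is arbitrary, and the covariance obeys a convexity condition satisfied by the Gaussian kernel. For two semi-infinite polymers started at distance $k$, the total variation distance at time $t$ exceeds $e^{-E}$ with probability $(k+E^2)\,t^{-2/3+o(1)}$. The polymers coalesce at time $k^{3/2+o(1)}$. Their total variation distance is $k\,t^{-2/3+o(1)}$ in the mean and $\exp(-t^{1/3+o(1)})$ almost surely. Solutions of the Hamilton--Jacobi equation synchronize almost surely at the same stretched exponential rate. For the quadratic Hamiltonian, this confirms a prediction of Rassoul-Agha, Sepp\"al\"ainen and Shen. The main tool is an anticoncentration estimate for cross-ratios of partition functions.
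\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper studies a Brownian path in a Gaussian random potential $\xi$ that is white in time and smooth in space. The \emph{quenched polymer measure} reweights the path by the exponential of the potential it collects. The free energy solves the viscous Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_t h=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi ,
\end{equation}
and $-\partial_xh$ solves the stochastically forced Burgers equation. If $\xi$ is white in space as well, \eqref{HJ} is the Kardar--Parisi--Zhang (KPZ) equation, which is exactly solvable and preserves Brownian motion. Neither feature is available for smooth $\xi$. For models of this type, the bounds in the literature on the wandering exponent are $3/5$ and $3/4$ \cite{BTV,Li,Mej}, while KPZ universality predicts $2/3$.

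On the circle, solutions driven by the same noise synchronize exponentially fast, a fact that goes back to Sinai \cite{Sin}. On the line, stationary solutions and their attraction properties were obtained in \cite{BL} for kick forcing and in \cite{DGR,JRS,Li} in continuous time. A central role is played by \emph{semi-infinite polymers} and their \emph{hyperbolicity}: two such polymers with a common direction have marginals that merge. See \cite{BK} for the conjectured link between this ergodic theory and KPZ scaling. For the inviscid kicked equation, Bakhtin \cite{Bak} recently showed that two minimizers eventually approach each other exponentially fast. That result does not address the time they need to come together.

The coalescence exponent $3/2$ is known in solvable models. See \cite{BSS,Pim,SS} for exponential last-passage percolation and \cite{Zha} for the directed landscape. Rassoul-Agha, Sepp\"al\"ainen and Shen \cite{RSS} proved it for the inverse-gamma polymer, together with bounds on the mean total variation distance. They predicted that hyperbolicity obeys the same exponent for stochastically forced viscous Hamilton--Jacobi equations in some generality. Without solvability, polynomial coalescence bounds with non-optimal exponents are known in first-passage percolation \cite{DEP}. See also the discussion in \cite{KRS}.

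We prove the prediction of \cite{RSS} for \eqref{HJ}, at every noise strength and for a class of smooth covariances. We also find the almost sure rate of hyperbolicity, which is much faster than the rate in the mean, and the tail probabilities that interpolate between the two. The same estimates give the almost sure rate in the one force--one solution principle.

The proofs start from two known identities. The first is a Gaussian integration by parts for the spatial derivative of the free energy. It was used by Gu and Quastel \cite{GQ} for the KPZ equation, and in \cite{RSZZ} for the O'Connell--Yor polymer. In those models the resulting two-path term is exactly a meeting probability. Here we can only compare it with one. The second identity gives the mean of a cross-ratio of partition functions through shear invariance, as in the work of De Luca and Le Doussal \cite{DL} on crossing probabilities.

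The new ingredient is a sign. For a suitable combination of three free energies, the integration by parts increases the cross-ratio, even when the latter is exponentially small (Lemmas \ref{l:drift} and \ref{l:pos}). This yields an anticoncentration bound, and from it an upper bound on the probability of disjoint polymers. The exponent in this bound is the one found by Hammond \cite{Ham} for Brownian last-passage percolation. A union bound over thin tubes, in the spirit of \cite{BHS}, then shows that two polymers cannot stay close without meeting.

\subsection*{Organization of the paper}
Section \ref{s:main} defines the model and states the results. Section \ref{s:incr} bounds the increments of the free energy and constructs the stationary polymer. Section \ref{s:disj} contains the disjointness estimates. The coalescence and tail bounds are proved in Section \ref{s:coal}, and the almost sure rates in Section \ref{s:as}. The appendix holds an a priori estimate and three deterministic lemmas.

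\subsection*{Notation and conventions}
$\PP$ is the law of the noise, $\|\cdot\|_q$ is the $L^q(\PP)$ norm, and $|I|$ is the length of an interval $I$. We identify measures with their densities. Constants $C,c$ may depend on the covariance and on parameters declared fixed, such as moment orders and the small exponents $\delta,\eta,\varepsilon$.

The letter $N$ denotes a large parameter. A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$, uniformly in the remaining parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\section{Main results}\label{s:main}

\subsection{Brownian polymer in a smooth environment}
Let $\varphi$ be a nonzero even Schwartz function and put $R=\varphi*\varphi$. Let $\xi$ be space-time white noise convolved in space with $\varphi$, so that its covariance is $\delta_0(s-s')R(x-x')$. Write $r=-R'$. We assume throughout that
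\begin{equation}\label{ass}
|r(u)|\le Ce^{-cu^2}\qquad\text{and}\qquad \varrho(u)=r(u)/u\ \text{ is nonincreasing on }(0,\infty).
\end{equation}
The second condition says that $R(\sqrt u)$ is convex. Together the conditions imply $r\ge0$ on $[0,\infty)$. There is no restriction on the size of $R$.

The basic example is $R(x)=\beta^2e^{-x^2}$ with any $\beta>0$. Another is $\varphi(x)=\psi(x^2)$ with $\psi$ smooth, convex and compactly supported on $[0,\infty)$. Indeed, such a $\varphi$ is the one-dimensional marginal of a radially nonincreasing function $\Phi$ on $\R^3$, and then $\varrho/2\pi$ is the radial profile of $\Phi*\Phi$.

The energy of a continuous path $\gamma$ on $[s,t]$ is the Wiener integral $H(\gamma)=\int_s^t\xi(u,\gamma_u)\,du$. Let $p_t$ be the standard heat kernel, and let $\mathbf E$ average over the Brownian bridge from $(s,x)$ to $(t,y)$. The \emph{partition function} and the \emph{free energy} are
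\[
Z(s,x;t,y)=p_{t-s}(y-x)\,\mathbf E\,e^{H(\gamma)},\qquad L=\log Z .
\]
The \emph{polymer from $(s,x)$ to $(t,y)$} is the bridge reweighted by $e^{H}$.

By Proposition \ref{p:incr} below, the \emph{Busemann function}
\begin{equation}\label{Bus}
B_s(x)=\lim_{T\to\infty}\bigl(L(s,x;T,0)-L(s,0;T,0)\bigr)
\end{equation}
exists in every $L^q$. Under the \emph{semi-infinite polymer measure} $\Pi_x$, the path starts at $(0,x)$ and its position at time $t$ has density proportional to $Z(0,x;t,z)e^{B_t(z)}$. Given this position, the path on $[0,t]$ is a point-to-point polymer. The measures $\Pi_x$ are Markov with common transition probabilities. Replacing $(T,0)$ by $(T,\theta T)$ in \eqref{Bus} gives the polymers of direction $\theta$. A shear maps these to the case $\theta=0$, so we treat only that case.

Let $\cN_t(x,y)$ be the quenched probability that independent paths from $\Pi_x$ and $\Pi_y$ have not met by time $t$. This is the tail of the coalescence time in the classical coupling, in which the paths merge on meeting. Let
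\[
\cD_t(x,y)=d_{\rm TV}\bigl(\Pi_x\{\gamma_t\in\cdot\},\,\Pi_y\{\gamma_t\in\cdot\}\bigr).
\]
We show in Section \ref{s:planar} that
\begin{equation}\label{DN}
\cD_t\le\cN_t\le2\cD_t ,
\end{equation}
so each result below applies to both quantities.

\subsection{Coalescence bounds}
The first two theorems treat starting points that are close and far on the scale $t^{2/3}$.

\begin{theorem}\label{t:slow}
For each $\varepsilon>0$ there is $t_0$ such that, for $t\ge t_0$ and $1\le k\le t^{2/3}$,
\[
k\,t^{-2/3-\varepsilon}\le\EE\,\cD_t(0,k)\le\EE\,\cN_t(0,k)\le k\,t^{-2/3+\varepsilon}.
\]
\end{theorem}

\begin{theorem}\label{t:fast}
For each $\varepsilon,p>0$ there is $t_0$ such that, for $t\ge t_0$ and $k\ge t^{2/3+\varepsilon}$,
\[
\PP\bigl(1-\cN_t(0,k)>4e^{-k^2/(16t)}\bigr)\le t^{-p}.
\]
\end{theorem}

Thus the coalescence time $\tau_k$ of two polymers at distance $k$ satisfies $\log\tau_k/\log k\to3/2$ in annealed probability as $k\to\infty$.

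\subsection{Total variation distance}
The next theorem is our main result. It describes the distribution of the quenched distance, from polynomially small values down to its typical size.

\begin{theorem}\label{t:tail}
For each $\varepsilon>0$ there is $t_0$ such that, for $t\ge t_0$, $1\le k\le t^{2/3}$ and $\log t\le E\le t^{1/3}$,
\[
(k+E^2)\,t^{-2/3-\varepsilon}\le\PP\bigl(\cD_t(0,k)\ge e^{-E}\bigr)\le(k+E^2)\,t^{-2/3+\varepsilon}.
\]
\end{theorem}

Informally, shocks of age $t$ have density $t^{-2/3}$, and a polymer can cross a shock at distance $E^2$ at an energy cost of order $E$. For fixed starting points the mean in Theorem \ref{t:slow} therefore comes from rare environments. The almost sure behavior is different.

\begin{theorem}\label{t:as}
Almost surely, for all $x\ne y$,
\[
\cD_t(x,y)=\exp\bigl(-t^{1/3+o(1)}\bigr)\qquad\text{as }t\to\infty .
\]
\end{theorem}

\subsection{Synchronization}
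For a function $h_0$ and an integer $n\ge1$, let
\[
h^n(x)=\log\int Z(0,x;n,z)\,e^{h_0(z)}\,dz .
\]
After time is reversed, this is the solution of \eqref{HJ} at time $0$, started from $h_0$ at time $-n$. Let $\mathcal H_M$ be the set of measurable $h_0$ with $|h_0(z)|\le M(1+|z|)^{1/2}\log(2+|z|)$.

\begin{theorem}\label{t:sync}
Almost surely, for every $M\ge1$,
\[
\sup_{h_0\in\mathcal H_M}\ \sup_{|x|\le M}\bigl|h^n(x)-h^n(0)-B_0(x)\bigr|=\exp\bigl(-n^{1/3+o(1)}\bigr)\qquad\text{as }n\to\infty .
\]
\end{theorem}

\subsection{Transversal fluctuations}
Coalescence also controls the position of a single path, down to unit scale.

\begin{corollary}\label{c:trans}
Let $\varepsilon>0$. Then $\EE\,\Pi_0\{|\gamma_t|>t^{2/3+\varepsilon}\}\to0$. For large $t$ and $1\le k\le t^{2/3}$,
\[
\sup_z\EE\,\Pi_0\{\gamma_t\in[z,z+k]\}\le k\,t^{-2/3+\varepsilon}.
\]
\end{corollary}

\begin{remark}
These results identify exponents. The errors $t^{\pm\varepsilon}$ are larger than the constant and logarithmic errors obtained in \cite{RSS} for a solvable model. The proofs use shear invariance and \eqref{ass}, so they do not cover nonquadratic Hamiltonians or arbitrary covariances.
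\end{remark}

\section{Free energy increments and the stationary polymer}\label{s:incr}

\subsection{Symmetries and planarity}\label{s:planar}
The kernel $Z$ is positive, smooth in $(x,y)$, and satisfies the Chapman--Kolmogorov equation. Kernels over disjoint time intervals are independent. Put
\[
\bL(s,x;t,y)=\log\bigl(Z(s,x;t,y)/p_{t-s}(y-x)\bigr).
\]
The law of $\xi$, and hence of $\bL$, is invariant under translations, under reflections of space and of time, and under the shears $(s,x)\mapsto(s,x+\theta s)$. In particular, $(x,y)\mapsto\bL(s,x;t,y)$ is a stationary field on $\R^2$.

For $I=[x,x']$ and $J=[y,y']$ define the logarithmic \emph{cross-ratio}
\[
G_{s,t}(I\times J)=L(s,x;t,y)+L(s,x';t,y')-L(s,x;t,y')-L(s,x';t,y).
\]
Exchanging two paths at their first meeting preserves the sum of their energies. So the Karlin--McGregor argument \cite{KM} applies: independent polymers from $(s,x)$ to $(t,y)$ and from $(s,x')$ to $(t,y')$ meet with probability $e^{-G}$. Thus $G\ge0$. Being additive over rectangles, $G$ increases with $I$ and $J$. By the stationarity of $\bL$,
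\begin{equation}\label{EG}
\EE\,G_{s,t}(I\times J)=\frac{|I|\,|J|}{t-s}.
\end{equation}
The inequality $G\ge0$ says that $Z(s,x';t,y)/Z(s,x;t,y)$ increases in $y$. Hence the position of a polymer at any time is stochastically increasing in each endpoint.

Given a terminal function $g>0$ at time $t$, let $P_x$ be the probability density proportional to $Z(0,x;t,z)g(z)$. For $x<x'$, the law of the endpoints of two independent paths, on the event that they have not met, is
\begin{equation}\label{pair}
\begin{aligned}
\fm_t(z,z')&=P_x(z)P_{x'}(z')\bigl(1-e^{-G_{0,t}([x,x']\times[z,z'])}\bigr)\\
&=P_x(z)P_{x'}(z')-P_x(z')P_{x'}(z),\qquad z<z'.
\end{aligned}
\end{equation}
Its total mass is $d_{\rm TV}(P_x\otimes P_{x'},P_{x'}\otimes P_x)\le2d_{\rm TV}(P_x,P_{x'})$. With $g=e^{B_t}$, this and the coupling inequality give \eqref{DN}. Since $P_{x'}/P_x$ is monotone,
\begin{equation}\label{cdf}
d_{\rm TV}(P_x,P_{x'})=\sup_\zeta\bigl(P_{x'}\{z>\zeta\}-P_x\{z>\zeta\}\bigr)=\sup_\zeta\fm_t\{z\le\zeta<z'\}.
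\end{equation}
So $\cD_t(x,x')$ increases with the interval $[x,x']$. By the Markov property it is nonincreasing in $t$.

\subsection{Local regularity}
Let $\cY$ be the family of all processes $\bL(s,x;t,\cdot)$ and $\bL(s,\cdot\,;t,y)$. The following bound is proved in Appendix \ref{a:apriori}.

\begin{lemma}\label{l:apriori}
Uniformly in $Y\in\cY$ and $z,z'\in\R$, for $q\ge2$ and $n\ge1$,
\[
\|Y(z)-Y(z')\|_q\le C\sqrt q\,|z-z'|^{2/3},\qquad\|Y^{(n)}(z)\|_q\le C_{n,q},
\]
where $C$ does not depend on $q$.
\end{lemma}

Put $\Lambda=(\log N)^{0.55}$ and fix $n$ and $\delta>0$. Use chaining and the Sobolev inequality on unit intervals, followed by a union bound. For each $Y\in\cY$ this gives, w.o.p., for all $|z|\le N^2$ and $z'\in\R$,
\begin{equation}\label{reg}
|Y(z)-Y(z')|\le\Lambda(1+|z-z'|)^{3/4},\qquad\max_{1\le i\le n}|Y^{(i)}(z')|\le(N+|z'|)^\delta .
\end{equation}

The polymer from $(0,x)$ to $(t,y)$ has, at time $s$, a density
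\begin{equation}\label{marg}
\mu_s(z)\propto\exp\Bigl(-\frac{(z-z_0)^2}{2\sigma^2}+Y(z)\Bigr),\qquad z_0=x+\frac st(y-x),\quad\sigma^2=\frac{s(t-s)}t,
\end{equation}
where $Y$ is a sum of two members of $\cY$. Lemma \ref{l:tail} shows that such a density has Gaussian tails beyond any radius that is \emph{admissible} in the sense defined there.

\subsection{Integration by parts}
For integrable functions $\nu,\nu'$ on $\R$ define the antisymmetric form
\[
\{\nu,\nu'\}=\iint R'(z-z')\,\nu(z)\nu'(z')\,dz\,dz'
=\iint_{z<z'}r(z'-z)\bigl(\nu(z)\nu'(z')-\nu(z')\nu'(z)\bigr)\,dz\,dz'.
\]

\begin{lemma}\label{l:ibp}
Let $L,L_1,\dots,L_n$ be point-to-point free energies over $[0,t]$, with marginals $\mu_s,\mu^1_s,\dots,\mu_s^n$. Let $F=\Phi(L_1,\dots,L_n)$, where $\Phi$ is smooth with polynomially bounded gradient. Put $\nu^F_s=\sum_i\partial_i\Phi\,\mu_s^i$. Then
\[
\EE[F\,\partial_x\bL]=\EE\int_0^t\Bigl(1-\frac st\Bigr)\{\mu_s,\nu_s^F\}\,ds,\qquad
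\EE[F\,\partial_y\bL]=\EE\int_0^t\frac st\,\{\mu_s,\nu_s^F\}\,ds .
\]
\end{lemma}

\begin{proof}
Write the bridge as a straight line plus a bridge from $0$ to $0$. Then
\[
\partial_y\bL=\frac{\mathbf E[K(\gamma)e^{H(\gamma)}]}{\mathbf Ee^{H}},\qquad K(\gamma)=\int_0^t\frac st\,\partial_z\xi(s,\gamma_s)\,ds .
\]
For fixed $\gamma$, the variable $K(\gamma)$ is Gaussian and $\EE[K(\gamma)H(\gamma')]=\int_0^t(s/t)R'(\gamma_s-\gamma'_s)\,ds$. Integrate by parts with respect to $K(\gamma)$. The factor $e^{H(\gamma)}$ contributes $R'(0)=0$. The denominator contributes $\{\mu_s,\mu_s\}=0$. The factor $F$ gives the stated term. The proof for $\partial_x$ is the same.
\end{proof}

Now take $\tilde x<x$. Let $\tmu_s$ and $\mu_s$ be the marginals of the polymers from $(0,\tilde x)$ and $(0,x)$ to a common point $(t,y)$. The ratio $\alpha=\tmu_s/\mu_s$ is nonincreasing. Define
\[
S(s)=\iint_{z<z'}\mu_s(z)\mu_s(z')\bigl(\alpha(z)-\alpha(z')\bigr)\,dz\,dz',\qquad j(s)=\int\mu_s^2\,|\alpha'|\,dz .
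\]
By \eqref{pair}, $S(s)$ is the probability that the two paths have not met by time $s$. Inserting the factor $r(z'-z)$ in the integral for $S(s)$ gives $\{\tmu_s,\mu_s\}$, which is therefore nonnegative.

\begin{lemma}\label{l:flux}
For $0<s_1<s_2<t$ we have $\int_{s_1}^{s_2}j(s)\,ds=S(s_1)-S(s_2)$. For fixed $q$ and $\delta>0$, uniformly in $\tilde x,x,y,t$,
\[
\Bigl\|\int_0^t\{\tmu_s,\mu_s\}\,ds\Bigr\|_q\le C(2+t)^{\delta}.
\]
\end{lemma}

\begin{proof}
First replace $\xi$ by its averages over a time mesh, so that the forward and backward equations hold classically. Let $f=Z(0,x;s,\cdot)$ and $g=Z(s,\cdot\,;t,y)$. The potential cancels in $\partial_s(fg)=\frac12(f''g-fg'')$. So $\mu$ and $\tmu$ both solve $\partial_s\mu=\frac12\mu''-(\mu g'/g)'$. Since $S=2\int\mu(z)\int_{-\infty}^z\tmu\,dz-1$, an integration by parts gives
\[
S'=-\int(\tmu\mu'-\tmu'\mu)=-j .
\]
After multiplication by the two partition functions, the integrated identity is polynomial in the kernels and their spatial derivatives. These converge in every $L^q$ as the mesh vanishes, with Gaussian bounds in $z$. The first claim follows, and in particular $\int_0^tj\le1$.

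For the second claim let $N=2+t$, and use a translation and a shear to take $x=y=0$. The integrand is at most $\|r\|_\infty$. So the times within $N^\delta$ of $0$ or $t$ contribute at most $CN^\delta$. Fix any other $s$, so that $\sigma^2\ge N^\delta/2$ in \eqref{marg}, and work on the event \eqref{reg}.

The radius $\sigma^2$ is admissible, so pairs $z<z'$ with $|z'|>\sigma^2$ make a negligible contribution to $\{\tmu_s,\mu_s\}$. By \eqref{ass}, so do pairs with $z'-z>\Lambda$. For the remaining pairs and $p\in[z,z']$,
\[
\mu_s(z)\mu_s(z')\le e^{C\Lambda^{7/4}}\mu_s(p)^2\le N^\delta\mu_s(p)^2,
\]
because $\Lambda^{7/4}=o(\log N)$. Write $\alpha(z)-\alpha(z')=\int_z^{z'}|\alpha'(p)|\,dp$ and use $\int_0^\infty ur(u)\,du<\infty$. We obtain $\{\tmu_s,\mu_s\}\le CN^\delta j(s)+N^{-1}$ w.o.p. Integrate in $s$. The exceptional events contribute a negligible amount in $L^q$, since the integrand is bounded.
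\end{proof}

\subsection{Diffusive increments}

\begin{proposition}\label{p:incr}
The limit \eqref{Bus} exists in every $L^q$. The process $B_s$ is continuous, has stationary increments, depends only on the noise after time $s$, and has a law that does not depend on $s$. For $s<t$,
\begin{equation}\label{cons}
e^{B_s(x)}\propto\int Z(s,x;t,z)\,e^{B_t(z)}\,dz\qquad\text{as a function of }x .
\end{equation}
For fixed $q$ and $\delta\in(0,1/6)$, uniformly over $Y\in\cY$ and $Y=B_s$,
\begin{equation}\label{diff}
\|Y(z)-Y(z')\|_q\le C|z-z'|^{1/2+\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Let $x>0$ and $X=\bL(0,x;t,0)-\bL(0,0;t,0)$. Let $\mu^v_s$ denote the marginals of the polymer from $(0,v)$ to $(t,0)$. For even $q$, apply Lemma \ref{l:ibp} with $F=X^{q-1}$ and integrate over the starting point $v$:
\[
\EE X^q\le(q-1)\,\EE\Bigl[X^{q-2}\int_0^x\!\!\int_0^t\bigl(\{\mu_s^0,\mu_s^v\}+\{\mu_s^v,\mu_s^x\}\bigr)\,ds\,dv\Bigr].
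\]
H\"older's inequality and Lemma \ref{l:flux} give, for any fixed $\delta'>0$,
\begin{equation}\label{difft}
\|X\|_q\le C(2+t)^{\delta'}x^{1/2}.
\end{equation}

It remains to remove the dependence on $t$. Put $X_T(x)=L(0,x;T,0)-L(0,0;T,0)$. Let $|x|\le\sqrt t$, $T\ge2t$ and $N=t$. By \eqref{reg} and Lemma \ref{l:tail}, w.o.p.\ the polymers from $0$ and from $x$ to $(T,0)$ lie in $[-t^{9/10},t^{9/10}]$ at time $t$, with quenched probability at least $1-1/t$. Lemma \ref{l:comp} and \eqref{EG} now give
\[
\EE|X_T(x)-X_t(x)|\le C(1+|x|)\,t^{-1/10}.
\]
Here we used that all $L^q$ norms of $X_T(x)$ and $X_t(x)$ are $O(1+|x|)$, by Lemma \ref{l:apriori}. The same fact and the Cauchy--Schwarz inequality give
\[
\|X_T(x)-X_t(x)\|_q\le C(1+|x|)\,t^{-1/(20q)}.
\]
This proves convergence in \eqref{Bus}.

For large $|x|$ choose $t=|x|^{20q}$ and $\delta'=\delta/(20q)$. Then \eqref{difft} gives \eqref{diff} for time spans $T\le2t$, and the last display extends it to $T\ge2t$. For bounded $|x|$ use Lemma \ref{l:apriori}. Time reversal covers the other half of $\cY$.

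The process $X_T$ is an increment of a stationary process minus $x^2/2T$. So $B_0$ has stationary increments, satisfies \eqref{diff}, and has a continuous version. Finally, $\EE e^{2X_T(z)}\le Ce^{C|z|^{4/3}}$ by Lemma \ref{l:apriori}. Hence the Chapman--Kolmogorov integrals converge in $L^1$, which gives \eqref{cons}.
\end{proof}

As before, \eqref{diff} implies that for fixed $\delta>0$ and each such $Y$, w.o.p.,
\begin{equation}\label{reg2}
|Y(z)-Y(z')|\le N^\delta(1+|z-z'|)^{1/2+\delta}\qquad\text{for all }|z|\le N^2,\ z'\in\R .
\end{equation}
Taking $\delta$ small compared with $\eta$ in Lemma \ref{l:tail} gives the following.

\begin{corollary}\label{c:conf}
Fix $\eta>0$ and let $1/2\le\sigma^2\le N$. Let $Y$ be a sum of at most two processes from $\cY\cup\{B_s\}$, and let $\mu(z)\propto\exp(-(z-z_0)^2/2\sigma^2+Y(z))$. Then w.o.p., for all $|z_0|\le N^2$ and $w\ge\sigma^{4/3}N^\eta$,
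\[
e^{-w^2/\sigma^2}\le\mu\{\pm(z-z_0)\ge w\}\le e^{-w^2/(4\sigma^2)}.
\]
For fixed $M$ and $|z_0|\le M$, the same holds with $Y+h_0$ in place of $Y$, simultaneously for all $h_0\in\mathcal H_M$.
\end{corollary}

\section{Disjointness estimates}\label{s:disj}

The first theorem of this section says that polymers joining two short intervals are very likely to meet.

\begin{theorem}\label{t:disj}
Fix $\delta\in(0,1)$. There is $C$ such that, for large $t$, intervals with $|I|,|J|\le t$, and $1\le E\le t^{-\delta}(|I|\wedge|J|)^{1/2}$,
\[
\PP\bigl(G_{0,t}(I\times J)\ge e^{-E}\bigr)\le\frac{C\,|I|\,|J|}{tE}.
\]
\end{theorem}

Markov's inequality and \eqref{EG} give this bound for the event $G\ge E$. The content of the theorem is that the threshold can be lowered to $e^{-E}$. For $|I|=|J|=\epsilon t^{2/3}$ and the largest allowed $E$, the bound is $C\epsilon^{3/2}t^\delta$.

The second theorem bounds the cost of keeping two polymers apart.

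\begin{theorem}\label{t:apart}
Fix $x<x'$ and $\eta\in(0,1)$. For $1\le s\le N$ put $W_s=s^{2/3}N^\eta$. Let $\fm_s$ be the measure \eqref{pair} with $g=1$ or $g=e^{B_s}$. Then w.o.p.
\[
\fm_s\{z\le-W_s,\ z'\ge W_s\}\ge\exp(-s^{1/3}N^{3\eta}).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{t:disj}}
Take $N=t$. For $x_1<x_2$ and $y_1<y_2$, let $L_{ik}=L(0,x_i;t,y_k)$, with marginals $\mu_{ik}$ at time $s$. Put
\[
G=G_{0,t}([x_1,x_2]\times[y_1,y_2]),\qquad\Gamma=e^G-1,\qquad\Theta=\log\Gamma .
\]
Here $\Gamma>0$ almost surely, because two bridges avoid each other with positive probability. Write
\[
\mu=\mu_{22},\qquad\mu_{12}=(1+a)\mu,\qquad\mu_{21}=(1+b)\mu .
\]
The functions $a$ and $b$ are nonincreasing and have $\mu$-mean zero. Each $\mu_{ik}$ is a normalized product of a kernel from $x_i$ and a kernel to $y_k$. Hence $e^G\mu_{11}=(1+a)(1+b)\mu$, and integration gives $\Gamma=\int ab\,\mu$. In the notation of Lemma \ref{l:ibp},
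\[
\nu_s^\Theta=\frac{e^G}\Gamma(\mu_{11}+\mu_{22}-\mu_{12}-\mu_{21})=\Bigl(\frac{ab}\Gamma-1-a-b\Bigr)\mu .
\]
Define
\begin{equation}\label{AQ}
\begin{aligned}
\cA(a)&=\iint_{z<z'}r(z'-z)\bigl(a(z)-a(z')\bigr)\,\mu(dz)\mu(dz'),\\
\cQ(a,b)&=\iint_{z<z'}r(z'-z)\,a(z)a(z')\bigl(b(z)-b(z')\bigr)\,\mu(dz)\mu(dz'),
\end{aligned}
\end{equation}
so that $\{a\mu,\mu\}=\cA(a)$ and $\{a\mu,ab\mu\}=-\cQ(a,b)$.

We integrate by parts against
\[
\mathcal V=(\partial_{x_1}+\partial_{x_2}+\partial_{y_1}+\partial_{y_2})\bigl(2\bL_{22}-\bL_{12}-\bL_{21}\bigr).
\]
Let $\Psi$ be smooth with compactly supported derivative. Then $\Psi(\Theta)$ is a smooth Lipschitz function of $G$. Since $2\mu_{22}-\mu_{12}-\mu_{21}=-(a+b)\mu$, adding the two identities of Lemma \ref{l:ibp} gives
\begin{equation}\label{ward}
\EE[\mathcal V\,\Psi(\Theta)]=\EE\Bigl[\Psi'(\Theta)\int_0^t\cB(s)\,ds\Bigr],\qquad
\cB=\cA(a)+\cA(b)+\frac{\cQ(a,b)+\cQ(b,a)}\Gamma .
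\end{equation}
The terms $\cQ$ have no definite sign, and $\Gamma$ may be exponentially small. Nevertheless, the following holds.

\begin{lemma}\label{l:drift}
We have $\cB\ge0$. Fix $C_0$ and $\delta\in(0,1)$. If $1\le x_2-x_1\le C_0t$, then $\int_0^t\cB(s)\,ds\ge t^{-\delta}$ w.o.p.
\end{lemma}

\begin{proof}
Lemma \ref{l:pos}, applied to $(a,b)$ and to $(b,a)$, gives
\begin{equation}\label{Bpos}
\cB(s)\ge\inf_\zeta\int|a'(p)|\iint_{z<p<z'}\omega_\zeta(z,z')\,\mu(dz)\mu(dz')\,dp\ge0,
\end{equation}
with $\omega_\zeta$ as in \eqref{omega}. We compare the middle expression with the meeting rate $j(s)$ of the pair $\tmu=\mu_{12}$, $\mu=\mu_{22}$. Put $\lambda=\log(\mu/\tmu)$. Then $j=\int\iota$, where
\[
\iota=\mu^2|a'|=\mu\tmu\lambda'=\tmu\mu'-\tmu'\mu .
\]
Since $\omega_\zeta$ degenerates near $\zeta$, we must show that $\iota$ is not concentrated near a point.

\emph{Step 1: good times.} By a translation and a shear, assume $x_2=y_2=0$. Let $\ell=t^{-\delta/11}$ and $s\in[\ell,t-\ell]$, so that $\sigma^2\ge\ell/2$. Let $\cC$ and $\tilde\cC$ be the intervals of radius $w=\ell^{-1/4}(\sigma+\sigma^2)$ around the centers of $\mu$ and $\tmu$ in \eqref{marg}.

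Fix $n$ with $\ell^{n-1}\le t^{-10}$. Call $s$ \emph{good} if \eqref{reg} holds for the three members of $\cY$ that enter $\mu$ and $\tmu$. We take the exponent in \eqref{reg} so small that their first $n$ derivatives are at most $\ell^{-1/20}$ on $[-t^2,t^2]$. Each $s$ is good w.o.p.

At a good time $w$ is admissible. So the integrals of $\mu+|\mu'|$ outside $\cC$ and of $\tmu+|\tmu'|$ outside $\tilde\cC$ are negligible. Within distance $\ell$ of $\cC$ we have $|(\log\mu)'|\le C\ell^{-3/4}$, and similarly for $\tmu$. It follows that:
\begin{enumerate}
\item[(i)] $\sup\mu\le\int|\mu'|\le t$, and the same holds for $\tmu$;
\item[(ii)] the integral of $\iota$ outside $\cC\cap\tilde\cC$ is negligible;
\item[(iii)] $\mu$ and $\tmu$ vary by at most a factor $2$ on any interval of length $\ell$ that meets $\cC\cap\tilde\cC$.
\end{enumerate}

\emph{Step 2: $\iota$ is spread out.} The function $\lambda'\ge0$ equals $(x_2-x_1)/s$ plus a difference of derivatives of members of $\cY$. On an interval $U$ as in (iii), it is therefore within $t^{-9}$ of a Taylor polynomial of degree less than $n$. All norms on such polynomials are equivalent, so
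\[
\sup_U\lambda'\le C\ell^{-1}\int_U\lambda'+Ct^{-9}.
\]
By (i) and (iii), $\iota\le C\ell^{-1}j(s)+t^{-5}$ on $\cC\cap\tilde\cC$. With (ii), it follows that for every $\zeta$ the set
\[
K_\zeta=\{p\in\cC\cap\tilde\cC:\ |p-\zeta|\ge2\ell^2\}
\]
satisfies $\int_{K_\zeta}\iota\ge\frac12(j(s)-t^{-2})$.

Near zero, $\varrho'(u)=-\frac13R^{(4)}(0)u+O(u^3)$, and $R^{(4)}(0)=\int(\varphi'')^2>0$. Hence $\omega_\zeta(z,z')\ge c\ell^4(z'-z)$ whenever $p\in K_\zeta$ and $p-\ell^2<z<p<z'<p+\ell^2$. By (iii), the inner integral in \eqref{Bpos} is at least $c\ell^{10}\mu(p)^2$ for $p\in K_\zeta$. So at good times
\begin{equation}\label{Bj}
\cB(s)\ge c\ell^{10}\bigl(j(s)-t^{-2}\bigr).
\end{equation}

\emph{Step 3: the total meeting rate.} At $s=\ell$ the intervals $\cC$ and $\tilde\cC$ have length $o(1)$, and their centers are at least $1/2$ apart. So $S(\ell)=1-o(1)$ w.o.p. At $s=t-\ell$ both intervals lie within $C\ell^{1/4}$ of the origin, and there $\lambda'\le C\ell^{-1/20}$. So $d_{\rm TV}(\mu,\tmu)=o(1)$ and $S(t-\ell)=o(1)$ w.o.p. By Lemma \ref{l:flux}, $\int_\ell^{t-\ell}j\ge1/2$ w.o.p.

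It remains to discard the times that are not good. For $Y$ and $z_0$ as in \eqref{marg}, let $\Lambda_*$ be the least constant such that, for all $z$,
\[
|Y(z)-Y(z_0)|\le\Lambda_*(1+|z-z_0|)^{3/4},\qquad|Y'(z)|\le\Lambda_*(1+|z-z_0|).
\]
By Lemma \ref{l:apriori}, all moments of $\Lambda_*$ are bounded. The radius $Ct(t+\Lambda_*)$ is admissible, so $\int|\mu'|\le C(t+\Lambda_*)^3$. The same argument applies to $\tmu$. Since $j\le2\int|\mu'|\int|\tmu'|$, we get $\|j(s)\|_2\le Ct^6$. By the Cauchy--Schwarz inequality, the integral of $j$ over the times that are not good has negligible mean. Thus w.o.p.\ the good times carry at least $1/4$ of $\int j$. Integrating \eqref{Bj} over them finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:disj}]
Let $I_i$ and $J_i$ be concentric with $I$ and $J$ and $2i+1$ times as long. Let $\Theta_i$ be the value of $\Theta$ for $I_i\times J_i$, and put
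\[
p_i=\PP(\Theta_i\ge-E-i).
\]
Since $\Gamma\ge G$, it suffices to bound $p_0$. We use only $i\le\lceil4/\delta\rceil$.

Choose $x_1,x_2$ uniformly from the left and right components of $I_{i+1}\setminus I_i$. Choose $y_1,y_2$ in the same way from $J_{i+1}\setminus J_i$. The four points are independent of each other and of the noise, and for the rest of this proof $\PP$ and $\EE$ include them. By monotonicity, $\Theta_i\le\Theta\le\Theta_{i+1}$. Since $\Theta<G$, \eqref{EG} gives
\begin{equation}\label{pi}
p_i\le\frac{C|I||J|}{tE}+\PP(-E-i\le\Theta\le E).
\end{equation}

Take a smooth nondecreasing $\Psi$ with compactly supported derivative, such that $\Psi=0$ on $(-\infty,-E-i-1]$, $\Psi'=1$ on $[-E-i,E]$, and $\Psi\le CE$. By \eqref{ward} and Lemma \ref{l:drift} with $\delta/8$ in place of $\delta$,
\begin{equation}\label{weg}
\PP(-E-i\le\Theta\le E)\le t^{\delta/8}\,\EE[\mathcal V\,\Psi(\Theta)]+t^{-3}.
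\end{equation}

Each term of $\mathcal V$ is the derivative of some $\bL$ in one of the four variables. Average first over that variable. In it, $\Psi(\Theta)$ is monotone, nonnegative, and at most $CE\,\mathbf 1\{\Theta_{i+1}\ge-E-i-1\}$. For a term $\partial_{x_1}\bL_{12}$, say, the second mean value theorem bounds the average by
\[
CE\,\mathbf 1\{\Theta_{i+1}\ge-E-i-1\}\;|I|^{-1}\operatorname{osc}\bL_{12},
\]
where the oscillation is over an interval of length $|I|$. By \eqref{diff} this oscillation is at most $t^{\delta/8}|I|^{1/2}$ w.o.p., and it has polynomially bounded moments. The other terms are alike, with $|J|$ in place of $|I|$ for the $y$ variables. Therefore
\[
\EE[\mathcal V\,\Psi(\Theta)]\le CEt^{\delta/8}(|I|\wedge|J|)^{-1/2}p_{i+1}+t^{-3}\le Ct^{-7\delta/8}p_{i+1}+t^{-3}.
\]
Together with \eqref{pi} and \eqref{weg}, this gives
\[
p_i\le\frac{C|I||J|}{tE}+t^{-\delta/2}p_{i+1}+t^{-2}.
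\]
Iterate $\lceil4/\delta\rceil$ times. The error terms are absorbed because $|I||J|/(tE)\ge1/t$.
\end{proof}

\subsection{Proof of Theorem \ref{t:apart}}
Let $J_s=[-W_s,W_s]$ and $q(s)=1-\exp(-G_{0,s}([x,x']\times J_s))$. A cross-ratio differs from its mean \eqref{EG} by two increments of $\bL$ across the first interval. So \eqref{reg2} gives, w.o.p.,
\[
G_{0,s}([x,x']\times J_s)\ge1\quad\text{for }1\le s\le2,\qquad G_{s,2s}(J_s\times J_{2s})\ge1\quad\text{for }1\le s\le N/2 .
\]

The number $q(2s)$ is the probability that the polymers from $(0,x)$ to $(2s,-W_{2s})$ and from $(0,x')$ to $(2s,W_{2s})$ do not meet. By Corollary \ref{c:conf}, w.o.p.\ the first is left of $-W_s$ at time $s$ with probability at least $e^{-2W_s^2/s}$. The second is right of $W_s$ with at least the same probability. Condition on the two positions and use the monotonicity of $G$ in each half. This gives
\[
q(2s)\ge\tfrac12e^{-4W_s^2/s}\,q(s).
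\]
Iterating over dyadic scales, $q(s)\ge\exp(-Cs^{1/3}N^{2\eta})$ w.o.p. By \eqref{pair}, the quantity in the theorem is at least $q(s)\,P_x\{z\le-W_s\}\,P_{x'}\{z\ge W_s\}$. One more application of Corollary \ref{c:conf} completes the proof.\qed

\section{Coalescence of semi-infinite polymers}\label{s:coal}

In this section $N=t$, and the terminal function at any time $s$ is $e^{B_s}$.

\subsection{Proof of Theorem \ref{t:fast} and of the lower bound in Theorem \ref{t:slow}}
Let $z$ and $z'$ be independent with laws $P_0$ and $P_k$ at time $t$. By \eqref{pair}, the quenched meeting probability is twice the probability that $z>z'$. So it is at most
\[
2P_0\{z\ge k/2\}+2P_k\{z'\le k/2\}.
\]
Corollary \ref{c:conf} and translation invariance give Theorem \ref{t:fast}.

In the same way, $\EE\,\cD_t(0,y)\ge1/2$ for $y\ge t^{2/3+\eta}$. Let $1\le k\le t^{2/3}$ and $n=\lceil t^{2/3+\eta}/k\rceil$. The triangle inequality and stationarity give $\EE\,\cD_t(0,nk)\le n\,\EE\,\cD_t(0,k)$. Hence, for small $\eta$ and large $t$,
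\begin{equation}\label{low}
\EE\,\cD_t(0,k)\ge\tfrac14k\,t^{-2/3-\eta},\qquad\PP\bigl(\cD_t(0,k)\ge1/t\bigr)\ge\tfrac18k\,t^{-2/3-\eta}.
\end{equation}
The second bound follows from the first because $\cD_t\le1$.\qed

\subsection{Proof of the upper bound in Theorem \ref{t:tail}}
Fix a small $\eta>0$. We prove the bound with $\varepsilon=3\eta$. We may assume $E\le t^{1/3-\eta}$, since otherwise the bound exceeds one. Set
\[
\delta=\eta/8,\qquad d=t^{2/3-\eta},\qquad W=t^{2/3+\delta},\qquad J=[-W,W],\qquad E_0=t^{-\delta}d^{1/2}.
\]
Note that $E=o(E_0)$. Let $n=\lceil16/\eta\rceil$ and $s_i=it/n$.

\smallskip
\emph{Step 1: nearby paths meet.} Call an interval $[(l-1)d,(l+1)d]$ with $l\in\mathbb Z$ a \emph{window} if it meets $J$. Call a sequence of windows $I_1,\dots,I_n$ \emph{bad} if
\[
G_{s_i,s_{i+1}}(I_i\times I_{i+1})\ge e^{-E_0}\qquad\text{for all }1\le i<n .
\]
These $n-1$ events are independent. By Theorem \ref{t:disj}, each has probability at most $Cd^2/(tE_0)=Ct^{-3\eta/2+\delta}$. So a bad sequence exists with probability at most
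\[
C\,t^{(\eta+\delta)n}\,t^{-(3\eta/2-\delta)(n-1)}\le t^{-2}.
\]

Suppose there is no bad sequence. Take independent paths from $\Pi_0$ and $\Pi_k$, and condition on their positions at the times $s_1,\dots,s_n$. If at each of these times they lie in $J$ and within distance $d$ of each other, then they share a sequence of windows. In that case they avoid each other with conditional probability at most $e^{-E_0}$. By Corollary \ref{c:conf}, w.o.p.\ each of the $2n$ positions leaves $J$ with quenched probability at most $e^{-t^{1/3}}$. So, outside an event of probability $2t^{-2}$,
\[
\cD_t(0,k)\le\cN_t(0,k)\le\sum_{i=1}^n\fm_{s_i}\{z'-z>d\}+e^{-E_0}+2ne^{-t^{1/3}} .
\]
It therefore suffices to show, for each $s=s_i$, that
\begin{equation}\label{goal}
\PP\bigl(\fm_s\{z'-z>d\}\ge e^{-2E}\bigr)\le C(k+E^2)\,t^{-2/3+2\eta+5\delta}.
\end{equation}

\smallskip
\emph{Step 2: distant paths require a near tie.} For $0\le\theta\le t^{-1/3}$, let $P_x^\theta$ and $\fm^\theta$ be the measures at time $s$ with terminal function $e^{B_s(z)+\theta z}$. Then
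\[
P_x^\theta(z+\theta s)\propto\exp\Bigl(-\frac{(z-x)^2}{2s}+\bL(0,x;s,z+\theta s)+B_s(z+\theta s)\Bigr).
\]
The field $\bL(0,\cdot\,;s,\cdot)$ is stationary, and $B_s$ is independent of it with stationary increments. Hence the probability of
\[
\cE_\theta=\bigl\{\fm^\theta\{z'-z>d\}\ge e^{-2E}\bigr\}
\]
does not depend on $\theta$. We bound the Lebesgue measure of the set of $\theta$ for which $\cE_\theta$ occurs.

By Corollary \ref{c:conf}, w.o.p.\ all the measures $P_0^\theta$ and $P_k^\theta$ give mass at most $e^{-t^{1/3}}$ to $J^c$. Work on this event and put $G=G_{0,s}([0,k]\times J)$. On $J\times J$ we have $\fm^\theta\le(G\wedge1)\,P_0^\theta\otimes P_k^\theta$. So $\cE_\theta$ implies $G\ge e^{-3E}$.

For $\zeta\in\frac d2\mathbb Z$ let $A_\zeta=[-W,\zeta]$ and $A'_\zeta=[\zeta+d/2,W]$. At most $CW/d=o(t)$ of the products $A_\zeta\times A'_\zeta$ are nonempty, and they cover $\{z'-z>d\}\cap(J\times J)$. Since $E\ge\log t$, the event $\cE_\theta$ also implies that for some $\zeta$
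\begin{equation}\label{tie}
P_0^\theta(A_\zeta)\ge e^{-3E}\qquad\text{and}\qquad P_k^\theta(A'_\zeta)\ge e^{-3E}.
\end{equation}

Suppose that \eqref{tie} holds for $\theta_1<\theta_2$ with the same $\zeta$. For $z\in A_\zeta$ and $z'\in A'_\zeta$,
\[
P_0^{\theta_2}(z)\,P_k^{\theta_1}(z')\le e^{G-(\theta_2-\theta_1)d/2}\,P_0^{\theta_2}(z')\,P_k^{\theta_1}(z).
\]
Integration gives $e^{-6E}\le e^{G-(\theta_2-\theta_1)d/2}$, that is, $\theta_2-\theta_1\le2(G+6E)/d$. Sum over $\zeta$ and average over $\theta$. Up to a negligible error,
\[
\PP(\cE_0)\le Ct^{1/3}\,\frac W{d^2}\Bigl(\EE\,G+E\,\PP(G\ge e^{-3E})\Bigr).
\]

Now enlarge $[0,k]$ to $[0,K]$, where $K=(k+E^2)t^{3\delta}$. This increases $G$. Since $3E\le s^{-\delta}(K\wedge|J|)^{1/2}$, Theorem \ref{t:disj} applies. With \eqref{EG}, it bounds the expression in parentheses by $CKW/t$. Hence
\[
\PP(\cE_0)\le CK\,t^{-2/3}(W/d)^2,
\]
which is \eqref{goal}.\qed

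\subsection{Proof of the lower bound in Theorem \ref{t:tail}}
Since $e^{-E}\le1/t$, \eqref{low} gives the lower bound $\frac18k\,t^{-2/3-\eta}$. If $E\le t^{4\eta}$, this is at least $c(k+E^2)t^{-2/3-9\eta}$.

Suppose $E>t^{4\eta}$ and put $s=(Et^{-4\eta})^3\le t/2$. Then $W_s=E^2t^{-7\eta}$. Let $\cD'$ be the total variation distance at time $t$ between the polymers started from $(s,-W_s)$ and $(s,W_s)$. It has the law of $\cD_{t-s}(0,2W_s)$. By \eqref{low}, $\cD'\ge1/t$ with probability at least $cE^2t^{-2/3-8\eta}$.

By monotonicity, \eqref{DN}, the Markov property and Theorem \ref{t:apart}, w.o.p.
\[
2\cD_t(0,k)\ge\cN_t(0,1)\ge\exp(-s^{1/3}t^{3\eta})\,\cD'=\exp(-Et^{-\eta})\,\cD'.
\]
When $\cD'\ge1/t$, the right side exceeds $2e^{-E}$. Taking the larger of the two lower bounds, with $\eta$ small, completes the proof.\qed

\subsection{Proofs of Theorem \ref{t:slow} and Corollary \ref{c:trans}}
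The lower bound in Theorem \ref{t:slow} is \eqref{low}. For the upper bound, \eqref{DN} gives $\EE\,\cN_t\le2/t+2\,\PP(\cD_t\ge1/t)$. Apply Theorem \ref{t:tail} with $E=\log t$.

The first claim of Corollary \ref{c:trans} follows from Corollary \ref{c:conf}. For the second, translation invariance gives
\[
\EE\,\Pi_0\{\gamma_t\in[z,z+k]\}=\EE\bigl[\Pi_0\{\gamma_t\le z+k\}-\Pi_k\{\gamma_t\le z+k\}\bigr]\le\EE\,\cD_t(0,k),
\]
and Theorem \ref{t:slow} applies.\qed

\section{Almost sure rates}\label{s:as}

\begin{proof}[Proof of Theorem \ref{t:as}]
Fix a small $\eta>0$. Apply Theorem \ref{t:tail} with $k=2t^{1/3}$, $E=t^{1/3-\eta}$ and $\varepsilon=\eta$. It gives
\[
\PP\bigl(\cD_t(-t^{1/3},t^{1/3})\ge\exp(-t^{1/3-\eta})\bigr)\le Ct^{-\eta}.
\]
In the other direction, fix rationals $x<x'$. By \eqref{cdf} and Theorem \ref{t:apart}, $\cD_t(x,x')\ge\exp(-t^{1/3+3\eta})$ w.o.p. Use the Borel--Cantelli lemma along $t=2^i$ for both bounds. Monotonicity of $\cD_t$ in time and in the interval extends them to all large $t$ and all $x\ne y$. Finally let $\eta\to0$.
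\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sync}]
It suffices to consider a fixed integer $M$. Let $\mathrm{Err}(n)$ denote the supremum in the theorem.

For the upper bound, let $N=2^i$, $2N<n\le4N$, $W=N^{2/3+\eta}$ and $J=[-W,W]$. By Corollary \ref{c:conf}, the following hold w.o.p., for all such $n$ and all $h_0\in\mathcal H_M$, each with quenched probability at least $1-e^{-N^{1/3}}$:
\begin{itemize}
\item the polymers from $\pm M$ with terminal function $e^{h_0}$ at time $n$ end in $[-W/2,W/2]$;
\item the polymers from $(0,\pm M)$ to $(n,\pm W/2)$ lie in $J$ at time $N$;
\item the paths under $\Pi_{\pm M}$ lie in $J$ at time $N$.
\end{itemize}
By stochastic monotonicity, for all $|x|\le M$ the polymer with terminal function $e^{h_0}$ and the polymer $\Pi_x$ lie in $J$ at time $N$, with probability at least $1-4e^{-N^{1/3}}$.

Apply Lemma \ref{l:comp} at time $N$, once with $g=\int Z(N,\cdot\,;n,y)e^{h_0(y)}dy$ and once with $g=e^{B_N}$. By \eqref{cons},
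\[
\mathrm{Err}(n)\le2G_{0,N}([-M,M]\times J)+Ce^{-N^{1/3}}.
\]
Enlarge $[-M,M]$ to an interval of length $N^{2/3-6\eta}$, and use Theorem \ref{t:disj} with $E=N^{1/3-4\eta}$. The cross-ratio exceeds $e^{-E}$ with probability at most $CN^{-\eta}$. This is summable over $N=2^i$, which proves the upper bound.

For the lower bound, compare $h_0=0$ with $h_0=(\log2)\mathbf 1_{\{z>0\}}$. Let $P_x$ be the endpoint laws at time $n$ for $g=1$. The two values of $h^n(1)-h^n(0)$ differ by
\[
\log\frac{1+P_1\{z>0\}}{1+P_0\{z>0\}}\ge\tfrac12\,\fm_n\{z\le0<z'\}.
\]
By Theorem \ref{t:apart} with $N=n$, we get $\mathrm{Err}(n)\ge\frac14\exp(-n^{1/3+3\eta})$ w.o.p. The Borel--Cantelli lemma completes the proof.
\end{proof}

\appendix
\section{Auxiliary results}

\subsection{Proof of Lemma \ref{l:apriori}}\label{a:apriori}
By symmetry it suffices to treat $Y(z)=\bL(0,0;t,z)$. For $u>0$ put
\[
\Delta_u(z)=Y(z+u)+Y(z-u)-2Y(z),\qquad T=u^{4/3}.
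\]
We claim that the negative part satisfies $\|\Delta_u(z)^-\|_q\le C\sqrt q\,u^{2/3}$.

As a function of the white noise on a time interval of length $T$, a free energy is Lipschitz with constant $\sqrt{R(0)T}$. If $T\ge t$, the claim follows from Gaussian concentration, since $\EE\Delta_u=0$.

If $T<t$, condition on the noise before time $t-T$, and let $f=Z(0,0;t-T,\cdot)$. By a shear that fixes time $t-T$, the conditional mean of $L(0,0;t,z)$ equals that of
\[
\log\int f(v)\,p_T(z-v)\,e^{\bL(t-T,v;t,0)}\,dv .
\]
This function of $z$ becomes convex when $z^2/2T$ is added. So the conditional mean of $\Delta_u(z)$ is at least $-u^2/T=-u^{2/3}$. Conditional Gaussian concentration gives the claim.

Next, iterate the identity
\[
Y(z+u)-Y(z)=\tfrac12\bigl(Y(z+2u)-Y(z)\bigr)-\tfrac12\Delta_u(z+u).
\]
The remainder vanishes by stationarity, and we obtain
\[
Y(z+u)-Y(z)\le\sum_{i\ge0}2^{-i-1}\Delta_{2^iu}(z+2^iu)^- .
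\]
The right side has $L^q$ norm at most $C\sqrt q\,u^{2/3}$. The left side has a symmetric law, by reflection and stationarity. This proves the first bound.

For the derivatives take $z=0$. It suffices to bound all moments of $\partial_z^nZ/Z$ for $t>2$, and of $\partial_z^ne^Y/e^Y$ for $t\le2$. In the second case, differentiation under $\mathbf E$ produces $e^H$ times a polynomial in Gaussian variables of bounded variance. Negative moments of $e^Y$ are bounded by Jensen's inequality.

For $t>2$, let $f=Z(0,0;t-1,\cdot)$ and write
\[
\frac{Z(0,0;t,z)}{f(0)}=\int\frac{f(v)}{f(0)}\,Z(t-1,v;t,z)\,dv .
\]
By the first bound, $\|f(v)/f(0)\|_q\le Ce^{C|v|^{4/3}}$. By the case $t\le2$, the $n$th derivative of the last kernel at $z=0$ has $L^q$ norm at most $C(1+|v|)^ne^{-v^2/2}$. So all derivatives of the left side have bounded moments. Its negative moments are bounded by Jensen's inequality over $v\in[0,1]$.\qed

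\subsection{Deterministic lemmas}

\begin{lemma}\label{l:tail}
Let $N^{-1}\le\sigma^2\le N$, $\kappa\in(0,1)$ and $\Lambda_0\ge0$. Let $\mu$ be a probability density proportional to $\exp(-(z-z_0)^2/2\sigma^2+Y(z))$, where $|Y(z)-Y(z_0)|\le\Lambda_0(1+|z-z_0|)^\kappa$. Call $w>0$ \emph{admissible} if
\[
w^2/\sigma^2\ge100\bigl(\Lambda_0(1+w)^\kappa+\log^2N\bigr).
\]
For large $N$ and admissible $w$, we have $\mu(z)\le e^{-(z-z_0)^2/(3\sigma^2)}$ when $|z-z_0|\ge w$, and
\[
e^{-w^2/\sigma^2}\le\mu\{\pm(z-z_0)\ge w\}\le e^{-w^2/(4\sigma^2)}.
\]
\end{lemma}

\begin{proof}
Take $z_0=0$ and $Y(0)=0$. For $|z|\ge w$ we have $|Y(z)|\le z^2/(100\sigma^2)$. Integrating over $|z|\le\sigma\wedge1$ shows that the normalizing constant is at least $N^{-1/2}e^{-2\Lambda_0}\ge e^{-w^2/(50\sigma^2)}$. The two upper bounds follow.

In particular $[-w,w]$ has mass at least $1/2$. So the normalizing constant is at most $4we^{w^2/(100\sigma^2)}$. For the lower bound, integrate over $[w,w+\sigma]$ and use $w\ge10\sigma$.
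\end{proof}

\begin{lemma}\label{l:comp}
Let $h(x)=\log\int Z(0,x;t,z)g(z)\,dz$, let $x<x'$, and let $J$ be an interval containing $0$. If $P_x(J^c),P_{x'}(J^c)\le\epsilon\le1/2$, then
\[
\bigl|h(x')-h(x)-L(0,x';t,0)+L(0,x;t,0)\bigr|\le G_{0,t}([x,x']\times J)+2\epsilon .
\]
\end{lemma}

\begin{proof}
Restricting both integrals to $J$ changes $h(x')-h(x)$ by at most $2\epsilon$. The ratio of the restricted integrals is an average over $J$ of the increasing function $Z(0,x';t,z)/Z(0,x;t,z)$. The logarithm of this function varies over $J$ by exactly $G_{0,t}([x,x']\times J)$.
\end{proof}

The last lemma is the source of the sign in Lemma \ref{l:drift}. For $z<z'$ and $\zeta\in\R$ define
\begin{equation}\label{omega}
\omega_\zeta(z,z')=(z'-z)\Bigl(\varrho(z'-z)-\varrho\bigl(z'-z+\operatorname{dist}(\zeta,[z,z'])\bigr)\Bigr)\ge0 .
\end{equation}

\begin{lemma}\label{l:pos}
Let $\mu$ be a probability density. Let $a$ and $b$ be nonincreasing $C^1$ functions of $\mu$-mean zero, with $ab\in L^1(\mu)$. Put $\Gamma=\int ab\,\mu$ and
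\[
\Omega_\zeta=\iint_{z<z'}\omega_\zeta(z,z')\bigl(a(z)-a(z')\bigr)\,\mu(dz)\mu(dz').
\]
Then, in the notation of \eqref{AQ},
\[
\Gamma\,\cA(a)+\cQ(a,b)\ge\Gamma\,\inf_\zeta\Omega_\zeta .
\]
\end{lemma}

\begin{proof}
For $\zeta\in\R$ and functions $f,g$, let
\[
M_\zeta=\int_{-\infty}^\zeta a\,\mu\ge0,\qquad X_{f,g}=\iint_{z\le\zeta<z'}r(z'-z)\,f(z)g(z')\,\mu(dz)\mu(dz').
\]
By Fubini's theorem, $\Gamma=\int M_\zeta|b'(\zeta)|\,d\zeta$ and $\cQ(a,b)=\int X_{a,a}|b'(\zeta)|\,d\zeta$. So it suffices to show, for each $\zeta$, that
\[
T=M_\zeta\bigl(\cA(a)-\Omega_\zeta\bigr)+X_{a,a}\ge0 .
\]

Write $a=a(\zeta)+u$ on the left of $\zeta$ and $a=a(\zeta)-v$ on the right, so that $u,v\ge0$. Let $m_-$ and $m_+$ be the masses of the two half-lines. Let $U$ and $V$ be the integrals of $u\mu$ and $v\mu$ over them. Since $a$ has mean zero,
\[
a(\zeta)=V-U,\qquad M_\zeta=m_-V+m_+U .
\]
Let $S_-$ and $S_+$ be the integrals of $(r(z'-z)-\omega_\zeta(z,z'))(a(z)-a(z'))\mu(dz)\mu(dz')$ over the pairs $z<z'$ that lie on the left and on the right of $\zeta$, respectively. As $\omega_\zeta$ vanishes on the other pairs,
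\begin{equation}\label{Texp}
T=M_\zeta(S_-+S_++X_{u,1}+X_{1,v})+(V-U)^2X_{1,1}+(V-U)(X_{u,1}-X_{1,v})-X_{u,v}.
\end{equation}

By \eqref{ass}, $r(x)+r(y)-r(x+y)\ge x(\varrho(x)-\varrho(x+y))$ for $x,y>0$. Hence, for $z_1<z_2\le\zeta<z_3$,
\[
r(z_2-z_1)-\omega_\zeta(z_1,z_2)+r(z_3-z_2)-r(z_3-z_1)\ge0 .
\]
Multiply by $u(z_1)-u(z_2)\ge0$ and by either $1$ or $v(z_3)$, and integrate against $\mu^{\otimes3}$. Symmetrizing the last two terms in $(z_1,z_2)$ gives the first two of the inequalities
\begin{align*}
\Delta_1&=m_+S_-+UX_{1,1}-m_-X_{u,1}\ge0,\\
\Delta_2&=VS_-+UX_{1,v}-m_-X_{u,v}\ge0,\\
\Delta_3&=US_++VX_{u,1}-m_+X_{u,v}\ge0 .
\end{align*}
The third is the mirror image of the second.

By reflection we may assume $U\ge V$. If $U=0$ then $T=0$. Otherwise, compare coefficients with \eqref{Texp}, using $m_-+m_+=1$. This gives the identity
\[
U\,T=(U-V)^2\Delta_1+\bigl(U+m_+(U-V)\bigr)\Delta_2+M_\zeta\,\Delta_3 ,
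\]
whose right side is nonnegative.
\end{proof}

\end{document}
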